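\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mdframed}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\setlist{itemsep=2pt,topsep=3pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\mass}{\operatorname{mass}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\ymin}{y_{\min}}
\renewcommand{\paragraph}[1]{\par\vspace{0.15cm}\noindent{\bf #1.}}

\title{Massively Parallel Computation of Approximate Matching\\ Below the $\sqrt{\log n}$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
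We give a randomized algorithm that computes a $(1+\eps)$-approximate maximum matching and a $(2+\eps)$-approximate minimum vertex cover of any graph in $\Ot(\log^{4/9} n)$ rounds of Massively Parallel Computation (MPC) with strongly sublinear memory. For a graph with $n$ vertices and $m$ edges, each machine has $O(n^\delta)$ words and all machines together have $O(m+n^{1+\delta})$ words, where $\eps$ and $\delta$ are arbitrary positive constants. The best previous bound, for any constant approximation factor, was $\Ot(\sqrt{\log n})$ rounds (Ghaffari and Uitto; Onak). Improving on it has been a central open problem of the area.
\end{abstract}

\section{Introduction and Related Work}
When a graph is spread over many small machines, the main cost of a computation is its number of communication rounds. The usual way to save rounds is to let each vertex collect everything that can influence it during many steps of a local algorithm, and then run those steps on one machine. The saving depends on how slowly this set of influences grows. In this paper we slow its growth for approximate maximum matching and minimum vertex cover.

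\subsection{Background: Prior Work and Model}
We first recall the model, and then group the known results by the memory of a machine.

\paragraph{Massively Parallel Computation} In the MPC model~\cite{KSV10,GSZ11}, the edges of a simple graph $G=(V,E)$, with $|V|=n$ and $|E|=m$, are distributed among machines that have $S$ words of $O(\log n)$ bits each. In one round, every machine computes locally and then exchanges messages with arbitrary other machines, sending and receiving at most $S$ words. The \emph{total memory} is $S$ times the number of machines.

\paragraph{Category I (Linear or Larger Memory)} For $S=n^{1+\Omega(1)}$, Lattanzi et al.~\cite{LMSV11} compute a maximal matching in $O(1)$ rounds. For near-linear $S$, Czumaj et al.~\cite{CLM18} approximate maximum matching in $O((\log\log n)^2)$ rounds. This was improved to $O(\log\log n)$~\cite{GGK18,ABB19} and extended to maximal matching~\cite{BHH19}.

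\paragraph{Category II (Strongly Sublinear Memory)} For $S=O(n^\delta)$ with a constant $\delta<1$, Ghaffari and Uitto~\cite{GU19} gave $\Ot(\sqrt{\log n})$-round algorithms for maximal independent set (MIS), maximal matching, approximate matching and approximate vertex cover. Onak~\cite{Ona18} obtained the same bound for the two approximation problems. These algorithms sparsify the graph so that the outcome of $s$ steps at a vertex depends on $2^{O(s^2)}$ vertices, which are known in advance. A machine can therefore simulate about $\sqrt{\log n}$ steps at a time. The following question has been open since then; see~\cite{GG25,ABGS25,MPS26} for recent statements.

\begin{center}
\begin{minipage}{0.8\textwidth}
\emph{Can maximum matching be approximated within a constant factor in substantially fewer than $\sqrt{\log n}$ rounds with strongly sublinear memory?}
\end{minipage}
\end{center}

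For Local Computation Algorithms (LCAs), Ghaffari~\cite{Gha22} removed the quadratic growth in the exponent and obtained an MIS algorithm with $\poly(\Delta)\log n$ queries, where $\Delta$ is the maximum degree. His queries are adaptive, so they cannot be collected in advance. Azarmehr et al.~\cite{ABGS25} showed that a modestly better non-adaptive LCA would answer the question above, and then ruled out that route: non-adaptive LCAs for approximate matching and vertex cover need $\Delta^{\Omega(\log\Delta/\log\log\Delta)}$ queries.

The $\sqrt{\log n}$ bound has recently been beaten for problems that are solved by peeling with a fixed degree threshold, such as low-outdegree orientation and densest subgraph. This is the work of Ghaffari and Grunau~\cite{GG25} and of Mitrovi\'c, Pan and Sheu~\cite{MPS26}. Matching uses a changing threshold, and \cite{MPS26} leave it as an open problem.

\paragraph{Side Remark} The known lower bound is $\Omega(\log\log n)$ rounds. It applies to component-stable algorithms and is conditional on a conjecture about connectivity~\cite{GKU19}.

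\subsection{Our Contribution}
We answer the question positively, with a polynomial improvement.

\begin{theorem}\label{thm:main}
For all constants $\delta,\eps\in(0,1)$, there is a randomized MPC algorithm with $O(n^\delta)$ words per machine and $O(m+n^{1+\delta})$ words of total memory that, with high probability, computes a $(1+\eps)$-approximate maximum matching and a $(2+\eps)$-approximate minimum vertex cover of any graph in
\[
O\big(\log^{4/9} n\cdot(\log\log n)^3\big)
\]
rounds.
\end{theorem}

The result is asymptotic, and the hidden constants are very large. We do not expect $4/9$ to be the right exponent, and reaching $\poly(\log\log n)$ rounds remains open. Our method does not improve the bounds for \emph{maximal} matching or MIS.

\subsection{A High-Level Outline of Our Method}
We start from the standard doubling algorithm for fractional matching, a relative of the peeling of Parnas and Ron~\cite{PR07}. Every edge begins with a tiny weight and doubles it as long as both endpoints have small load. This ends after $O(\log n)$ steps. During a \emph{phase} of $s$ steps, weights change by a factor of at most $2^s$. So $2^{O(s)}$ edges, sampled when the phase begins, suffice to estimate a load at any time in the phase. Paying this factor in every step gives the bound $2^{O(s^2)}$.

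We keep this way of fixing samples in advance from~\cite{GU19,Gha22}. We also follow the principle of~\cite{Gha22} that a step which reads a lot should be charged to many steps that read little. Our aim is to pay a factor of about $2^s$ only once per \emph{block} of $q$ steps.

\paragraph{Predicting loads} Suppose that the random walk defined by the current weights spreads out quickly. Then its transition matrix has few large eigenvalues, and its action is approximated by a linear combination of a few fixed functions. The coefficients can be learned from a small random \emph{panel} of vertices. All vertices use the same panel, including the members of the panel. Hence consecutive steps add to the number of vertices read, rather than multiplying it.

\paragraph{Pieces} Where the walk does not spread, it lingers in small sets. We move the edges inside these sets to separate, smaller \emph{pieces}, and we call this \emph{cleaning}. A vertex gives each of its pieces a capacity, and doubles the capacities that are used up. The pieces interact only between blocks. Shrinking a piece by a factor $2^c$ will cost a factor of only $2^{O(c/q)}$ in capacity. As a piece can shrink by only $\poly(n)$ overall, $O(\log n/q)$ doublings of capacities suffice, which is one per block.

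\paragraph{Cleaning within a phase} As weights grow, new small sets start to trap the walk. We therefore clean again in every \emph{batch} of $\kappa$ steps, by reweighting walks that were sampled at the start of the phase. In the end, a block multiplies the number of influences by $2^{\Ot(s+\kappa q^2)}$, and a cleaning multiplies it by $2^{\Ot(sq^2)}$. With $\kappa=q^3$ and $s=q^5$, a phase has $2^{\Ot(q^9)}$ influences. We can thus take $q\approx\log^{1/9}n$, and about $\log^{4/9}n$ phases suffice.

\paragraph{Related techniques} Davies-Peck~\cite{DP26} lets vertices place multiplicatively adjusted caps on clusters of edges, to save a $\log\log n$ factor for matching in the LOCAL model. Our capacities play the same role. His clusters have low diameter and are fixed, while our pieces are defined by the mixing of a walk and are refined over time. The dichotomy between few large eigenvalues and small non-expanding sets, proved by random walks, is due to Arora, Barak and Steurer~\cite{ABS15}. We prove a version with overlapping sets in which no edge is discarded. Approximating a kernel by sampled columns is the idea of the Nystr\"om method~\cite{WS00}. Our generation of random walks follows~\cite{LMOS20,KLNT21}.

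\subsection{Preliminaries}
\paragraph{Notations} Logarithms are in base $2$, $[t]=\{1,\dots,t\}$, and $(t)_+=\max\{t,0\}$. We assume that $n$ is sufficiently large. \emph{With high probability} (w.h.p.) means with probability $1-n^{-c}$ for any desired constant $c$. A fractional matching is a vector $z\in\mathbb{R}_{\ge0}^E$ with $\sum_{e\ni v}z_e\le1$ for each vertex $v$, and $|z|=\sum_e z_e$.

\paragraph{MPC primitives} Sorting, prefix sums, aggregation, and fetching the data stored with a list of identifiers take $O(1)$ rounds~\cite{GSZ11}. We use graph exponentiation~\cite{LW10} in the following form.

\begin{lemma}\label{lem:expo}
Consider a computation on $N$ items in $t\ge2$ stages. In stage $i$, each item updates its record using its private data and the records of at most $Q_i$ items, itself included. Suppose that these read sets are known in advance, and that $t$, $\prod_i Q_i$, and the sizes of records and private data are $n^{o(1)}$. Then the computation can be performed in $O(\log t)$ rounds with total memory $N\cdot n^{o(1)}$.
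\end{lemma}
\begin{proof}
For each dyadic interval of stages, each item stores its tree of direct and indirect reads during the interval, with the private data of the items in the tree. One fetch merges two adjacent intervals. Finally, each item evaluates its tree for the whole computation.
\end{proof}

\section{The Algorithm}
Section~\ref{sec:algo} describes an algorithm that finds a vertex cover and a fractional matching. Section~\ref{sec:obs} bounds its number of phases, and Section~\ref{sec:mpc} simulates a phase in $O(\log\log n)$ rounds. Section~\ref{sec:analysis} shows that the two outputs are within a constant factor of each other. Section~\ref{sec:complete} deduces Theorem~\ref{thm:main}.

\subsection{The Fractional Algorithm}\label{sec:algo}
\paragraph{Parameters} Let $L=\lceil\log n\rceil$ and $q=\lceil(L/\log^2L)^{1/9}\rceil$. A block has $q$ steps, a batch has $\kappa=q^3$ steps, and a phase has $s=q^5$ steps. We also set
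\begin{gather*}
\theta=\frac1{100q},\qquad \ell=200q\lceil\log 2L\rceil,\qquad \ymin=2^{-\lceil5L/q\rceil},\\
r=3000q^4\ell,\qquad R=2^r,\qquad b=400q^6\ell,\qquad B=2^b .
\end{gather*}
Thus $\theta r=30\kappa\ell$, $\theta b=4s\ell$, and $1/\ymin=n^{o(1)}$. We use the following without further mention: $2^\kappa$ exceeds any fixed polynomial in $L$, $2^{100(s+\kappa\ell)}\le R\le B$, and $2^{100s\ell}\le B$. The choice of $q$ ensures that
\begin{equation}\label{eq:budget}
R^{s/q}\cdot B^{s/\kappa}=2^{O(q^8\ell)}=2^{O(L/\log L)}=n^{o(1)}.
\end{equation}

\paragraph{Ports, links and pieces} Each vertex is \emph{alive} or \emph{dead}, and the dead vertices will form the cover. A vertex owns a number of \emph{ports}, and each port $p$ has a \emph{capacity} $y_p>0$. A \emph{piece} is a set of ports with distinct owners. Different pieces are disjoint, and $y(P)=\sum_{p\in P}y_p$.

A \emph{link} $e=pp'$ is created between two ports of one piece whose owners are adjacent in $G$. It \emph{represents} that edge, has a \emph{weight} $x_e>0$, and is \emph{active} or \emph{frozen}. A frozen link keeps its weight forever. The \emph{load} $x(p)$ is the total weight of all links at $p$, frozen ones included. Ports and links are never deleted. Capacities and weights are powers of two and never decrease. Every edge of $G$ with no dead endpoint will be represented by exactly one active link.

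\paragraph{The walk of a piece} Fix a phase and a piece $P$. Let $y^*$ and $x^*$ be the capacities and weights at the start of the phase. Define
\[
\pi(p)=\frac{y_p}{y^*(P)},\qquad \Lambda=\pi(P),\qquad
W(p,p')=\frac{x_{pp'}}{y_p},\qquad k_j(a,p)=\frac{W^j(a,p)}{\pi(p)},
\]
where $W(p,p')=0$ if there is no \emph{active} link $pp'$. Note that $\Lambda\ge1$. We use these definitions only when all loads are at most the capacities. Then $W$ describes a random walk that is killed at $p$ with probability $1-\sum_{p'}W(p,p')$. Since $\pi(p)W(p,p')$ is symmetric, the \emph{kernel} $k_j$ satisfies
\begin{equation}\label{eq:kernel}
k_j(a,p)=k_j(p,a),\qquad \sum_p\pi(p)k_j(a,p)\le1,\qquad k_{j+1}(a,p)=\sum_{p'}W(p,p')k_j(a,p').
\end{equation}
Each phase begins with an \emph{opening cleaning}, described below, which freezes some links. We write $\pi^*,W^*,k_j^*$ for the values just after it. In particular, $\pi^*$ is a probability distribution.

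\paragraph{Fixing the randomness} After the opening cleaning, the phase works with the four kinds of estimates below. Every use of an estimate has its own independent samples. The distributions of these samples depend only on starred quantities, so they can all be drawn in advance.

\begin{enumerate}[label=(E\arabic*)]
\item \emph{Load estimate $\tilde x(p)$.} Sample $R$ single steps of $W^*$ from $p$. A step along $e$ has value $y_p^*x_e/x_e^*$, and a killed step has value $0$. Take the average, and add the weight of the links at $p$ that were frozen by the end of the opening cleaning.

\item \emph{Capacity estimate of a vertex $v$.} Call a port \emph{old} if it was not created in the current phase. Sample $R$ old ports of $v$, with probabilities proportional to $y^*_p$. Multiply the average of $y_p/y_p^*$ by the total starred capacity of the old ports of $v$.

\item \emph{Kernel estimates $\hat k_j$, for $\ell\le j\le2\ell$.} Each port $a$ has a sequence of independent walks of $W^*$ of length $2\ell$ that start at $a$. Let $T_p=\lceil B^5/\pi^*(p)\rceil$. Let $\Omega_j(a,p)$ consist of those among the first $T_p$ walks from $a$ that are at $p$ at time $j$, and put
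\[
\tilde k_j(a,p)=\frac1{T_p\,\pi(p)}\sum_{\omega\in\Omega_j(a,p)}\ \prod_{i=1}^{j}\frac{W(\omega_{i-1},\omega_i)}{W^*(\omega_{i-1},\omega_i)} .
\]
If $|\Omega_j(a,p)|>B^7$, discard this set and let $\hat k_j(a,p)=0$. Otherwise let $\hat k_j(a,p)=(\tilde k_j(a,p)-1/B)_+$.

\item \emph{Prediction of $Wf$}, given $f:P\to[0,1]$ and \emph{features} $\phi:P\times P\to[0,R]$. Sample $d=R^2$ \emph{anchors} $a_1,\dots,a_d$ and $N=R^9$ \emph{training ports} $p_1,\dots,p_N$ independently from $\pi^*$. From each $p_i$, sample $R$ single steps of $W^*$. A step to $p'$ has value $f(p')W(p_i,p')/W^*(p_i,p')$, a killed step has value $0$, and $t_i$ is the average. For $\beta\in\mathbb{R}^d$ let $H_\beta(p)=\sum_i\beta_i\phi(a_i,p)$. By a fixed deterministic algorithm, solve the linear program
\begin{equation}\label{eq:lp}
\text{minimize}\quad\frac1N\sum_{i=1}^N\frac{\pi(p_i)}{\pi^*(p_i)}\,\big|H_\beta(p_i)-t_i\big|\qquad\text{subject to}\quad\sum_i|\beta_i|\le R .
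\end{equation}
The prediction is $H_\beta$, clipped to $[0,1]$. The training ports and the endpoints of their sampled steps form the \emph{panel} of the prediction.
\end{enumerate}

\paragraph{Cleaning} The next procedure uses decreasing thresholds $D_j$. It is given sets $S_j(a)$, called \emph{spots}. Roughly, $S_j(a)$ is the set where the walk from $a$ has density above $D_{j+1}$ at time $j$ or $j+1$.

\begin{mdframed}
\textbf{Procedure $\mathrm{Clean}(j_0,c^+,c^-)$ on a piece $P$.} Let
\[
c_{j_0}=c^+,\qquad c_{j+1}=\max\{c^-,\,c_j-\lfloor\theta c_j\rfloor\},\qquad D_j=2^{c_j},\qquad\zeta=2^{-\theta c^-}.
\]
A spot $S_j(a)\subseteq P$ is given for each $a\in P$ and each $j$ with $j_0\le j<j_0+\ell$.
\begin{itemize}
\item For each such $j$, each port $a$ independently becomes a \emph{$j$-center} with probability $\min\{1,L^2\pi(a)D_j/\zeta\}$.
\item For each $j$-center $a$, create a new piece. It contains a copy of each $p\in S_j(a)$, with the same owner and with capacity $8^{-\lfloor\theta c_j\rfloor}y_p$.
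\item If an active link $e$ of $P$ has both ends in $S_j(a)$ for some $j$-center $a$, take the first such pair $(j,a)$. Freeze $e$, and create an active link of weight $8^{-\lfloor\theta c_j\rfloor}x_e$ between the two copies in that new piece. We say that the edge represented by $e$ \emph{moves}.
\end{itemize}
\end{mdframed}

We use the procedure in two ways.
\begin{itemize}
\item The \emph{opening cleaning} is $\mathrm{Clean}(0,2L,b)$. To define $S_j(a)$, run $T=\lceil L^2y(P)/(\ymin D_{j+1})\rceil$ independent walks of $W$ from $a$. Include $p$ if, at time $j$ or at time $j+1$, more than $T\pi(p)D_{j+1}/2$ of them are at $p$.
\item A \emph{batch cleaning} is $\mathrm{Clean}(\ell,2b,r)$. Using fresh kernel estimates, $S_j(a)$ is the set of ports $p$ with $\max\{\hat k_j(a,p),\hat k_{j+1}(a,p)\}>D_{j+1}/2$.
\end{itemize}
In both cases $c_{j_0+\ell}=c^-$, because $c^+\le2L$, $\lfloor\theta c_j\rfloor\ge\theta c_j/2$ and $(1-\theta/2)^\ell\le1/(2L)$. In the analysis, walks and spots exist for all ports $a$, independently of the choice of centers and anchors. The simulation generates only the walks that can be needed.

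\paragraph{The Algorithm---Initialization} A short coarse process first reduces the graph to a set of vertices that is not much larger than a maximum matching.

\begin{mdframed}
\textbf{Initialization.} Let $\alpha=2^{\lceil L/q\rceil}$. Replace each edge by two opposite arcs of weight $2^{-L}/\alpha$. A vertex is \emph{saturated} if its outgoing weight is at least $1/2$, and \emph{blocked} if its incoming weight is at least $1/\alpha$. Repeat the following $q+2$ times: each unsaturated vertex multiplies the weights of its arcs to unblocked vertices by the largest power of two, at most $\alpha$, that keeps its outgoing weight at most $1$.

Let $z^0_e$ be the average weight of the two arcs of $e$. Declare the saturated vertices dead. Create one piece, with a port of capacity $1/\alpha$ for each blocked unsaturated vertex. For each edge between two such vertices, create an active link of weight $2^{-L}/\alpha$.
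\end{mdframed}

Incoming and outgoing weights never exceed $1$, so $z^0$ is a fractional matching. A vertex that uses a factor smaller than $\alpha$ becomes saturated. Thus an arc that still leads from an unsaturated vertex to an unblocked one at the end would have weight $2^{-L}\alpha^{q+1}>1$, which is impossible. So every edge with no saturated endpoint has two blocked endpoints and receives a link. The arcs have total weight $2|z^0|$. Hence there are at most $4|z^0|$ saturated vertices, and the initial ports have total capacity at most $2|z^0|$.

\paragraph{The Algorithm---Main Body} The algorithm now repeats the following phase.

\begin{mdframed}
\textbf{One phase.}
\begin{itemize}
\item \textbf{Part 1.} Every vertex whose ports have total capacity at least $1$ dies. Freeze all links at ports of dead vertices. Every port with no active link \emph{retires}: it leaves its piece, but keeps its owner and capacity. If no active link remains, stop. The remaining ports and nonempty pieces are called \emph{working}, and $y^*(P)$ refers to them. Pieces created later in this phase wait, unchanged, for the next phase.

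\item \textbf{Part 2.} Apply the opening cleaning to each working piece.

\item \textbf{Part 3.} Run $s/\kappa$ batches, simultaneously in all working pieces. A batch is as follows.
\begin{enumerate}[label=(\alph*)]
\item Apply a batch cleaning.
\item For the rest of the batch, $W,\pi,\Lambda,k_j$ denote the values at this moment, and $y^0$ denotes the capacities at this moment. Take load estimates $\tilde x(p)$. Take fresh kernel estimates, and let $\phi=\min\{\hat k_{2\ell},R\}$.
\item Run steps $\tau=1,\dots,\kappa$, grouped into blocks of $q$ steps. At the start of each block, every alive vertex whose capacity estimate is at least $1$ dies. In step $\tau$, let
\[
\hat x_\tau(p)=\tilde x(p)+y_p^0\sum_{\emptyset\ne I\subseteq[\tau-1]}f_I(p)\,h_I(p),
\]
where $f_I=\prod_{i\in I}f_i$, and $h_I$ is the prediction of $Wf_I$, made once for each $I$. Port $p$ is \emph{full} if $\hat x_\tau(p)\ge y_p/4$. Set $f_\tau(p)=1$ if $p$ is not full and its owner is alive, and $f_\tau(p)=0$ otherwise. Every active link $pp'$ with $f_\tau(p)=f_\tau(p')=1$ doubles its weight. At the end of each block, every port that was full in some step of the block doubles its capacity.
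\item Take new load estimates $\tilde x(p)$. Replace $y_p$ by the least power of two that is at least $\max\{y_p,2\tilde x(p)\}$.
\end{enumerate}
\end{itemize}
\end{mdframed}

When the algorithm stops, the set $C$ of dead vertices is a vertex cover. Let $x(uv)$ be the total weight of the links representing the edge $uv$, and let $x(v)=\sum_u x(uv)$. Then
\[
z^1_{uv}=\frac{x(uv)}{\max\{2,x(u),x(v)\}}
\]
is a fractional matching. The output is $C$ together with $z$, the larger of $z^0$ and $z^1$.

\subsection{Observations regarding the progress per phase}\label{sec:obs}
We call the estimates \emph{accurate} if the following conditions hold.
\begin{enumerate}[label=(A\arabic*)]
\item Each load estimate satisfies $|\tilde x(p)-x(p)|\le y_p^*/16$.
\item Each capacity estimate of $v$ is within $1/2$ of the total capacity of the old ports of $v$.
\item In an opening cleaning, $S_j(a)$ contains each $p$ with $\max\{k_j(a,p),k_{j+1}(a,p)\}>D_{j+1}$, and no $p$ for which this maximum is at most $D_{j+1}/4$.
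\item Kernel estimates satisfy $0\le\hat k_j\le k_j$ everywhere, and $\hat k_j\ge k_j-2/B$ wherever $k_j^*\le2B$.
\end{enumerate}
By (A3), (A4), \eqref{eq:kernel} and Markov's inequality, the spots of both kinds of cleaning satisfy
\begin{equation}\label{eq:spot}
\pi(S_j(a))\le 8/D_{j+1}.
\end{equation}
The next two claims hold deterministically for as long as all estimates are accurate. They do not depend on the quality of the predictions, which affects only the approximation factor.

\begin{claim}\label{clm:growth}
At the start of each phase and each batch, every port has $x(p)\le y_p$. During a batch, a weight grows by a factor of at most $2^\kappa$, and a capacity by a factor of at most $4^\kappa$. Consequently, in every batch,
\begin{equation}\label{eq:smooth}
W\le2^sW^*,\qquad \pi^*\le\pi\le4^s\pi^*,\qquad k_j\le2^{sj}k_j^*.
\end{equation}
\end{claim}
\begin{proof}
The inequality $x(p)\le y_p$ holds after the initialization. It holds for a port created by a cleaning, because weights and capacities are scaled equally. After (d), we have $x(p)\le\tilde x(p)+y_p^*/16\le y_p$. In (c), a weight doubles at most $\kappa$ times and a capacity at most $\kappa/q$ times. If (d) raises $y_p$, the new value is at most $4\tilde x(p)\le4(2^\kappa+1)y_p^0\le4^\kappa y_p^0$. Finally, a phase has $s/\kappa$ batches, and a working piece gains no links.
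\end{proof}

\begin{claim}\label{clm:progress}
At most $8L/s+1$ phases get past Part 1, and every working port has capacity at least $\ymin$.
\end{claim}
\begin{proof}
For an edge whose active link is $e=pp'$, in the piece $P$, define
\[
\Phi=\log x_e+q\log y_p+q\log y_{p'}-\tfrac14\log y(P).
\]
After the initialization, $\Phi\ge-L-(2q+1)\lceil L/q\rceil-L/4\ge-4L$. Part 1 can only increase $\Phi$. Consider an edge whose endpoints both survive a phase.

Suppose its link is active in a working piece during (c). In each block, either the link doubles $q$ times or one of its ports doubles its capacity. So the first three terms of $\Phi$ gain at least $\kappa$ in the batch. By Claim~\ref{clm:growth}, the last term loses at most $\kappa/2$. Hence an edge that does not move gains at least $s/2$ in the phase.

Suppose instead that the edge moves to the piece $P'$ of a $j$-center. The first three terms lose $(2q+1)\cdot3\lfloor\theta c_j\rfloor\le0.09c_j$. By \eqref{eq:spot}, $y(P')\le8y(P)/D_{j+1}$, so the last term gains at least $(c_{j+1}-3)/4\ge(0.99c_j-3)/4$. The net gain is at least $c_j/8\ge r/8\ge s$, and the edge then waits for the next phase.

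Thus $\Phi\ge-4L+is/2$ after $i$ phases. On the other hand, right after Part 1 we have $x_e,y_p,y_{p'}\le1$ and $y(P)\ge y_p$. Therefore $\Phi\le(q-\frac14)\log y_p\le0$. Both statements follow.
\end{proof}

After Part 1 the working ports have total capacity at most $n$. So there are at most $n/\ymin=n^{1+o(1)}$ of them.

\begin{claim}\label{clm:accurate}
With high probability, all estimates are accurate.
\end{claim}
\begin{proof}
There are $\poly(n)$ estimates. Consider one of them, and condition on the past, in which all estimates were accurate. The estimates (E1) and (E2) are unbiased averages of $R$ values in $[0,2^sy_p^*]$ and $[0,4^s]$, respectively. Hoeffding's inequality gives (A1) and (A2).

In an opening cleaning, the number of walks at $p$ at time $i$ has mean $T\pi(p)k_i(a,p)$. Moreover, $T\pi(p)D_{j+1}\ge L^2$ by Claim~\ref{clm:progress}. The Chernoff bound gives (A3).

For (A4), fix $j,a,p$. The mean of $|\Omega_j(a,p)|$ lies between $B^5k_j^*(a,p)$ and $2B^5k^*_j(a,p)$. So w.h.p.\ the set is discarded if $k_j^*(a,p)>2B^2$, and kept if $k^*_j(a,p)\le2B$. It remains to show that $|\tilde k_j-k_j|\le1/B$ when $k^*_j(a,p)\le2B^2$. The variable $\tilde k_j(a,p)$ is a sum of $T_p$ independent terms. By \eqref{eq:smooth}, each lies in $[0,2^{2s\ell}/B^5]$, and the sum has mean $k_j(a,p)\le2^{2s\ell+1}B^2$. Its variance is thus at most $2^{4s\ell+1}/B^3$. By Bernstein's inequality, it deviates by more than $1/B$ with probability at most $2\exp(-B/2^{4s\ell+3})$.
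\end{proof}

From now on, we assume at each point that the estimates made so far are accurate.

\subsection{MPC Simulation}\label{sec:mpc}
\paragraph{What needs to be done in a simulation} We have to generate the random walks, and then evaluate Part 3 without going through its steps one at a time.\footnote{Weights and capacities are powers of two with exponents $O(\log n)$, so all numbers are rationals with $n^{o(1)}$ bits. Sampling with finite precision adds only $1/\poly(n)$ to the failure probability.} The first task is solved by the method of~\cite{LMOS20,KLNT21}. We include a proof for our weighted setting. Fix a constant $\gamma>0$.

\begin{lemma}\label{lem:walks}
Let $W$ be the walk matrix of all working pieces, just before or just after the opening cleaning. Given a list of $T\le n^2$ starting ports, independent walks of length $2\ell$ from them can be generated, w.h.p., in $O(\log L)$ rounds with total memory $O(m)+(T+n^{1+\gamma})n^{o(1)}$.
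\end{lemma}
\begin{proof}
Round the length up to a power of two, $2^H$. Let $\nu_j(p)$ be the expected number of requested walks that are at $p$ at time $j$, and put
\[
u_j(p)=\nu_j(p)+n^\gamma L^2y_p/\ymin .
\]
Since $\sum_py_pW(p,p')\le y_{p'}$, we have $\sum_pu_j(p)W^i(p,p')\le u_{j+i}(p')$.

Suppose that we know integers $\tilde u_j(p)$ within a factor $2$ of $u_j(p)$. For $h=0,\dots,H$, each multiple $j<2^H$ of $2^h$, and each port $p$, we build $16^{H-h+1}\tilde u_j(p)$ walks of length $2^h$ from $p$, labeled $j$. Level $0$ consists of single steps, sampled by prefix sums and sorting. To build level $h+1$, take the first $16^{H-h}\tilde u_j(p)$ walks from $p$ labeled $j$, for each multiple $j$ of $2^{h+1}$. Extend each surviving one by an unused walk from its endpoint labeled $j+2^h$.

At a port $p'$, the expected demand is at most $2\cdot16^{H-h}u_{j+2^h}(p')$. The supply is at least four times this bound, so by the Chernoff bound it suffices w.h.p. Each walk is used at most once and is chosen without looking at its content. Hence the output agrees w.h.p.\ with a family of independent walks. Each level takes $O(1)$ rounds, and the memory bound holds because $16^H=\poly(L)$.

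It remains to find $\tilde u$. If $T\le n^\gamma$, round up the second term of $u_j(p)$. Otherwise, keep each request with probability $n^{-\gamma}$, solve this smaller instance recursively, and replace $\nu_j(p)$ by $n^\gamma$ times the observed count. By the Chernoff bound, the error is w.h.p.\ at most $u_j(p)/4$. The recursion has depth $O(1/\gamma)$.
\end{proof}

\begin{lemma}\label{lem:mpc}
With high probability, the fractional algorithm can be run in $O((L/s)\log L)$ rounds, with $O(n^\delta)$ words per machine and total memory $(m+n^{1+\gamma})n^{o(1)}$.
\end{lemma}
\begin{proof}
The initialization takes $O(q)\le O(L/s)$ rounds. Part 1 and the computation of the output take $O(1)$ rounds. By Claim~\ref{clm:progress}, it suffices to perform Parts 2 and 3 in $O(\log L)$ rounds.

\paragraph{Simulating Part 2} Choose the centers first, and generate walks only from them. W.h.p.\ the number of $j$-centers in $P$ is at most $\min\{|P|,2L^2D_j/\zeta\}$. We have $D_j/(\zeta D_{j+1})\le4^{2\theta L}=n^{o(1)}$. So the centers of $P$ request $n^{o(1)}y(P)/\ymin$ walks, which is $n^{1+o(1)}$ over all pieces. Lemma~\ref{lem:walks} provides the walks, and sorting yields the spots.

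By (A3) and the symmetry of the kernel, the ports $a$ with $p\in S_j(a)$ have $\pi$-measure at most $8/D_{j+1}$. Hence w.h.p.\ each port lies in the spots of only $n^{o(1)}$ centers. Each link fetches these lists from its two ports and determines whether it moves.

\paragraph{Drawing the samples of Part 3} For each batch cleaning, each $j$ and each port $a$, draw a uniform $\rho\in[0,1]$ in advance. Port $a$ will be a $j$-center if $\rho\le L^2\pi(a)D_j/\zeta$. By \eqref{eq:smooth}, this can happen only if $\rho\le4^sL^2\pi^*(a)D_j/\zeta$, in which case we call $a$ a \emph{candidate}. Since $D_j\le B^2$, w.h.p.\ each piece has $B^{O(1)}$ candidates. Also draw all samples for (E1), (E2) and (E4). All ports of a vertex share its samples for (E2), and all ports of a piece share its samples for (E4).

A value $\hat k_j(a,p)$ is needed only if $a$ is a candidate or an anchor. A piece $P$ has $B^{O(1)}$ such ports, and each needs at most $2B^5y^*(P)/\ymin$ walks per estimate. Again this is $n^{1+o(1)}$ walks in total. We generate them, form the sets $\Omega_j(a,p)$ by sorting, and discard the sets that are too large. Each port $p$ then stores $B^{O(1)}$ words of private data: its walks, its other samples, the candidates of its piece, and the starred values and random numbers that go with them.

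\paragraph{Simulating Part 3} The \emph{record} of a port $p$ is its history in the phase. It contains the capacities and estimated loads of $p$, the status of its owner, and the bits $f_\tau(p)$. It also contains the values $\phi(a,p)$ for the anchors $a$, and the centers whose spots contain $p$. This is $B^{O(1)}$ words. The weight and status of a link, at any time, are determined by its starred weight and the records of its two ports. A batch is therefore a sequence of stages of the following kinds.
\begin{itemize}
\item In (a), a port reads the candidates of its piece and the ports on its stored walks. In (b), it reads the ports on its stored walks and its samples for (E1). Each of these two stages reads $B^{O(1)}$ records.
\item At the start of a block, a port reads its owner's samples for (E2). In (d), it reads its samples for (E1). Each such stage reads at most $R+1$ records. Retired ports have constant capacity and take no part in the computation.
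\item The $q$ steps of a block form a \emph{single} stage. Port $p$ reads the union $U$ of the panels of all sets $I$ whose largest element lies in the block. We have $|U|\le2^\kappa N(R+1)\le R^{11}$. Port $p$ then simulates the block for all ports of $U\cup\{p\}$, as follows. Knowing $\hat x_\tau$ on these ports, it obtains $f_\tau$ on them. This determines the program \eqref{eq:lp} for each $I$ with largest element $\tau$. The solutions and the recorded features give $h_I$, and hence $\hat x_{\tau+1}$, on $U\cup\{p\}$. All ports of the piece solve the same programs, so their results are consistent.
\end{itemize}
All read sets are known once the samples are drawn. A phase has $O(s/\kappa)$ stages of the first kind and $O(s/q)$ other stages. By \eqref{eq:budget}, the product of the sizes of the read sets is $B^{O(s/\kappa)}R^{O(s/q)}=n^{o(1)}$. Lemma~\ref{lem:expo} computes all records in $O(\log L)$ rounds with total memory $n^{1+o(1)}$.

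Finally, each port creates its copies, and each link that was active fetches the records of its two ports and updates itself. This takes $(m+n)n^{o(1)}$ memory, also when accumulated over all phases.
\end{proof}

\subsection{Analysis of the Fractional Algorithm}\label{sec:analysis}
\paragraph{Intuitive Discussion} If all predictions were correct, a port would double its capacity only when its load is comparable to that capacity. The total capacity, which bounds the number of dead vertices, would then be comparable to the total weight. Two things disturb this argument: wrong predictions, and the capacity given to new pieces. We show that both are negligible. The main step is that cleaning makes the kernel $k_{2\ell}$ bounded up to a tiny error. This lets a few sampled columns of the kernel approximate $Wf$.

\subsubsection{Terminology and Port Classification}
Put $\eta=2^{-\theta r}=2^{-30\kappa\ell}$ and $\lambda=2^{-6\kappa}$. The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ of functions on a piece are taken with respect to $\pi$. Thus $\|g\|_1\le\sqrt\Lambda\,\|g\|_2$.
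\begin{itemize}
\item \textbf{Mass:} For $F:P\times P\to\mathbb{R}_{\ge0}$, let $\mass(F)=\sum_{a,p}\pi(a)\pi(p)F(a,p)$. Applying $W$ to the second argument of $F$ does not increase the mass, because $\sum_p\pi(p)W(p,p')\le\pi(p')$.
\item \textbf{Missed part:} In a cleaning, for $i\in\{j,j+1\}$, let $M_{j,i}(a,p)=k_i(a,p)$ if $k_i(a,p)>D_{j+1}$ and $p\notin S_j(a)$. Otherwise let $M_{j,i}(a,p)=0$. Here $k_i$ is the kernel before the cleaning.
\item \textbf{Good and bad ports:} A working port $p$ is \emph{good} in a batch if
\[
\sum_{\emptyset\ne I\subseteq[\kappa-1]}\big|h_I(p)-(Wf_I)(p)\big|\le\frac1{16},
\]
and \emph{bad} otherwise.
\item \textbf{Error:} Let $\err(p)$ be the sum of $4^\kappa y_p^0$ over the batches in which $p$ is bad. If $p$ was created by a cleaning, add its initial capacity to $\err(p)$.
\end{itemize}

\subsubsection{Key Lemmas}
\begin{claim}\label{clm:new}
With high probability, every cleaning of a piece $P$ creates ports of total capacity at most $2^{-\kappa}y(P)$.
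\end{claim}
\begin{proof}
W.h.p.\ there are at most $2L^2\Lambda D_j/\zeta$ $j$-centers. By \eqref{eq:spot}, each creates capacity at most $8^{-\lfloor\theta c_j\rfloor}\cdot8y^*(P)/D_{j+1}$. Both $D_j/D_{j+1}$ and $1/\zeta$ are at most $2^{\lfloor\theta c_j\rfloor}$, and $\Lambda y^*(P)=y(P)$. The total is therefore at most $16\ell L^2\zeta\,y(P)$. This suffices, as $\zeta\le\eta$.
\end{proof}

\begin{lemma}\label{lem:clean}
Consider a call of $\mathrm{Clean}(j_0,c^+,c^-)$ in which every missed part has mass at most $2\zeta\Lambda$. Let $k$ and $k'$ be the kernels before and after the call. With high probability,
\[
\mass\big((k'_{j_0+\ell}-2^{c^-})_+\big)\le\mass\big((k_{j_0}-2^{c^+})_+\big)+5\ell\zeta\Lambda .
\]
\end{lemma}
\begin{proof}
The call leaves $\pi$ unchanged and replaces $W$ by some $W'\le W$. Hence $k'_j\le k_j$. A set of ports of $\pi$-measure more than $\zeta/D_j$ contains a $j$-center with probability at least $1-e^{-L^2}$. So w.h.p.\ every link $pp'$ that stays active satisfies, for all $j$,
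\begin{equation}\label{eq:rare}
\pi\big(\{a: p,p'\in S_j(a)\}\big)\le\zeta/D_j .
\end{equation}
Let $F_j=(k'_j-D_j)_+$. By considering separately whether $p'$ lies in $S_j(a)$ or not, we get
\[
k'_j(a,p')\le D_{j+1}+F_j(a,p')+M_{j,j}(a,p')+D_j\cdot\mathbf 1[p'\in S_j(a)].
\]
For $p\in S_j(a)$, substitute this bound into the recurrence in \eqref{eq:kernel}, and use that the rows of $W'$ sum to at most $1$. For $p\notin S_j(a)$, we have $F_{j+1}(a,p)\le M_{j,j+1}(a,p)$. In both cases,
\[
F_{j+1}(a,p)\le M_{j,j+1}(a,p)+\sum_{p'}W'(p,p')\Big(F_j(a,p')+M_{j,j}(a,p')+D_j\cdot\mathbf 1[p,p'\in S_j(a)]\Big).
\]
Now take masses. By \eqref{eq:rare}, the last term contributes at most $\zeta\sum_{p,p'}\pi(p)W'(p,p')\le\zeta\Lambda$. Therefore $\mass(F_{j+1})\le\mass(F_j)+5\zeta\Lambda$. Summing over the $\ell$ values of $j$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:features}
With high probability, in every batch and every working piece, the features satisfy $0\le\phi\le\min\{k_{2\ell},R\}$ and $\mass(k_{2\ell}-\phi)\le6\ell\eta\Lambda$.
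\end{lemma}
\begin{proof}
We follow the phase from its beginning.

\paragraph{The opening cleaning} Here $\Lambda=1$ and $\zeta=2^{-4s\ell}$. By (A3), all missed parts vanish. Also $k_0\le n/\ymin\le2^{2L}$. By Lemma~\ref{lem:clean}, $(k^*_\ell-B)_+$ has mass at most $5\ell2^{-4s\ell}$ with respect to $\pi^*$. The same bound holds for $(k_j^*-B)_+$ for every $j\ge\ell$, because \eqref{eq:kernel} gives
\[
(k^*_{j+1}(a,p)-B)_+\le\sum_{p'}W^*(p,p')\,(k^*_j(a,p')-B)_+ .
\]
Let $X_j=\{(a,p):k_j^*(a,p)>2B\}$. On $X_j$ we have $k_j^*\le2(k_j^*-B)_+$. Hence
\[
\sum_{(a,p)\in X_j}\pi^*(a)\,(W^*)^j(a,p)\le10\ell\,2^{-4s\ell}.
\]

\paragraph{Later kernel estimates} Let $\ell\le j\le2\ell$. In any batch, before or after its cleaning, \eqref{eq:smooth} gives
\begin{equation}\label{eq:crowded}
\mass(k_j\mathbf 1_{X_j})=\sum_{(a,p)\in X_j}\pi(a)W^j(a,p)\le4^s\cdot2^{2s\ell}\cdot10\ell\,2^{-4s\ell}\le\eta/2 .
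\end{equation}
Together with (A4) and $\Lambda\le4^s$, this yields
\begin{equation}\label{eq:khat}
\mass(k_j-\hat k_j)\le\eta/2+2\Lambda^2/B\le\eta\Lambda .
\end{equation}

\paragraph{The batch cleaning} Here $\zeta=\eta$. Wherever $M_{j,i}$ is nonzero, we have $\hat k_i\le D_{j+1}/2<k_i/2$. So $M_{j,i}\le2(k_i-\hat k_i)$, and by \eqref{eq:khat} Lemma~\ref{lem:clean} applies. Outside $X_\ell$ we have $k_\ell\le2^{s\ell+1}B\le B^2=2^{c^+}$. Thus $\mass((k_\ell-2^{c^+})_+)\le\eta$ by \eqref{eq:crowded}. It follows that after the cleaning,
\[
\mass\big((k_{2\ell}-R)_+\big)\le(5\ell+1)\eta\Lambda.
\]
For the kernel after the cleaning and its estimate in (b), we have $0\le k_{2\ell}-\phi\le(k_{2\ell}-\hat k_{2\ell})+(k_{2\ell}-R)_+$. One more application of \eqref{eq:khat} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:predict}
Suppose that $\phi$ satisfies the conclusion of Lemma~\ref{lem:features}. Fix $f:P\to[0,1]$, and let $h$ be the prediction of $Wf$. Over the samples of this prediction, $\E\|h-Wf\|_1\le12\lambda\Lambda$.
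\end{lemma}
\begin{proof}
We first show that a good coefficient vector is likely to exist, and then that \eqref{eq:lp} finds one.

\paragraph{Using all columns} The operator $W$ is self-adjoint with respect to $\pi$. Let $\psi_i$ be an orthonormal eigenbasis, with eigenvalues $\sigma_i\in[-1,1]$, and put
\[
g=\sum_{i:\,|\sigma_i|\ge\lambda}\sigma_i^{1-2\ell}\langle f,\psi_i\rangle\psi_i .
\]
Since $\|f\|_2\le\sqrt\Lambda$, we have $\|g\|_2\le\lambda^{-2\ell}\sqrt\Lambda$ and $\|W^{2\ell}g-Wf\|_2\le\lambda\sqrt\Lambda$. Note that $(W^{2\ell}g)(p)=\sum_a\pi(a)k_{2\ell}(a,p)g(a)$, and define $\bar g(p)=\sum_a\pi(a)\phi(a,p)g(a)$. By Cauchy--Schwarz and \eqref{eq:kernel},
\begin{align*}
\|W^{2\ell}g-\bar g\|_1&\le\sum_{a,p}\pi(a)\pi(p)\,(k_{2\ell}-\phi)(a,p)\,|g(a)|\\
&\le\sqrt{\mass(k_{2\ell}-\phi)}\;\|g\|_2\ \le\ \sqrt{6\ell}\cdot2^{-15\kappa\ell}\cdot2^{12\kappa\ell}\Lambda\ \le\ \lambda\Lambda .
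\end{align*}
Hence $\|\bar g-Wf\|_1\le2\lambda\Lambda$.

\paragraph{Using only the anchors} Set $\beta_i=g(a_i)\pi(a_i)/(d\,\pi^*(a_i))$. Then $H_\beta(p)$ is an average of $d$ independent terms with mean $\bar g(p)$. Using $\pi\le4^s\pi^*$ and $\phi^2\le Rk_{2\ell}$, we obtain
\[
\E\|H_\beta-\bar g\|_2^2\le\frac{4^s}d\sum_{a,p}\pi(a)\pi(p)\,g(a)^2\phi(a,p)^2\le\frac{4^sR}{d}\|g\|_2^2\le\lambda^3\Lambda .
\]
Moreover, $\E\sum_i|\beta_i|=\|g\|_1\le\lambda^{-2\ell}4^s\le\lambda R$. By Markov's inequality, with probability at least $1-2\lambda$ this vector $\beta$ is feasible for \eqref{eq:lp} and satisfies $\|H_\beta-Wf\|_1\le3\lambda\Lambda$.

\paragraph{Fitting the coefficients} Fix the anchors. For a feasible $\beta$ and $p\sim\pi^*$, the random variable
\[
\frac{\pi(p)}{\pi^*(p)}\,\big|H_\beta(p)-(Wf)(p)\big|
\]
lies in $[0,R^3]$ and has mean $\|H_\beta-Wf\|_1$. It is $R^2$-Lipschitz in $\beta$ for the distance $\sum_i|\beta_i-\beta_i'|$. In this distance, the feasible set has an $R^{-3}$-net with at most $(3R^4)^d$ points. By Hoeffding's inequality, the average over the training ports is within $\lambda$ of the mean at all net points, except with probability $2(3R^4)^d\exp(-2N\lambda^2/R^6)\le\lambda/2$.

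Each $t_i$ is an average of $R$ values in $[0,2^s]$ with mean $(Wf)(p_i)$. So all $t_i$ are within $\lambda4^{-s}$ of their means, except with probability $\lambda/2$. Outside these two events, the objective of \eqref{eq:lp} is within $2\lambda+2/R\le3\lambda$ of $\|H_\beta-Wf\|_1$ for every feasible $\beta$.

Altogether, with probability at least $1-3\lambda$, the minimizer has error at most $3\lambda\Lambda+6\lambda\le9\lambda\Lambda$. Clipping does not increase the error, and the clipped error is always at most $\Lambda$. The lemma follows.
\end{proof}

\begin{claim}\label{clm:good}
Let $p$ be good in a batch. Then $x(p)\le y_p$ throughout the batch. Whenever $y_p$ is raised in the batch, its new value is at most $16x(p)$.
\end{claim}
\begin{proof}
Before step $\tau$, the weight of an active link $pp'$ has been multiplied in this batch by
\[
\prod_{i<\tau}\big(1+f_i(p)f_i(p')\big)=1+\sum_{\emptyset\ne I\subseteq[\tau-1]}f_I(p)f_I(p').
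\]
So the load of $p$ has grown by exactly $y_p^0\sum_{\emptyset\ne I\subseteq[\tau-1]}f_I(p)(Wf_I)(p)$. By goodness and (A1), $|\hat x_\tau(p)-x(p)|\le y_p/8$.

If $p$ is not full, then $x(p)\le3y_p/8$ before the step, and $x(p)\le3y_p/4$ after it. If $p$ is full, its load does not change and is at least $y_p/8$. In that case the doubled capacity is at most $16x(p)$. If (d) raises $y_p$, then $\tilde x(p)>y_p^*/2$. So $x(p)\ge\frac78\tilde x(p)$, while the new capacity is at most $4\tilde x(p)$.
\end{proof}

\subsubsection{Proof of the Main Statement}
\begin{lemma}\label{lem:approx}
With probability $1-o(1)$, the fractional algorithm outputs a vertex cover $C$ and a fractional matching $z$ with $|C|\le202|z|$.
\end{lemma}
\begin{proof}
Let $Y$ be the final total capacity of all ports, let $X$ be the final total weight of all links, and let $\mathcal E=\sum_p\err(p)$.

\paragraph{The error is small} Fix a batch and condition on everything up to (b). The function $f_I$ depends only on predictions for sets with a smaller largest element, and on capacity estimates. It is thus independent of the samples used for $h_I$, and Lemma~\ref{lem:predict} applies. For each working piece $P$,
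\[
\E\sum_{\text{bad }p\in P}4^\kappa y_p^0\le4^\kappa\cdot16\,y^*(P)\sum_I\E\|h_I-Wf_I\|_1\le192\cdot2^{-3\kappa}\,y^0(P).
\]
Sum over the pieces, and note that $\sum_Py^0(P)\le Y$. By Markov's inequality, the bad ports of this batch contribute at most $2^{-\kappa}Y$ to $\mathcal E$, except with probability $192\cdot4^{-\kappa}$. By Claim~\ref{clm:progress}, there are at most $L$ batches and at most $L$ phases. Adding the contribution of the cleanings from Claim~\ref{clm:new}, with probability $1-o(1)$ we have
\[
\mathcal E\le3L\,2^{-\kappa}Y\le Y/100.
\]

\paragraph{Capacities are paid for by weights} Consider the last time that $y_p$ was set. If this was in a batch in which $p$ was good, then $y_p\le16x(p)$ by Claim~\ref{clm:good}. If it was in a batch in which $p$ was bad, or when a cleaning created $p$, then $y_p\le\err(p)$. Otherwise $y_p$ is the capacity given by the initialization. Summing over all ports,
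\begin{equation}\label{eq:Y}
Y\le32X+\mathcal E+2|z^0| .
\end{equation}

\paragraph{Weights are almost feasible} Fix a vertex $v$, and consider the last block in which $v$ survives the capacity check. By (A2), its old ports have total capacity at most $2$ during the steps of that block. After these steps, each retired or good port of $v$ has load at most that capacity. Each bad port has load at most $2^\kappa y^0_p\le\err(p)$. No link at $v$ doubles afterwards. The ports of $v$ created in this phase or later never increase their load, so they also have $x(p)\le\err(p)$. Hence
\[
x(v)\le2+\sum_{p\text{ owned by }v}\err(p).
\]
This also holds if there is no such block, as then no link at $v$ ever doubles. By the definition of $z^1$,
\begin{equation}\label{eq:X}
X-2|z^1|\le\sum_{v:\,x(v)>2}\ \sum_{u}x(uv)\Big(1-\frac2{x(v)}\Big)=\sum_v(x(v)-2)_+\le\mathcal E .
\end{equation}

Combining \eqref{eq:Y} and \eqref{eq:X} gives $Y\le64|z^1|+2|z^0|+33\mathcal E$, and so $Y\le96|z^1|+3|z^0|$. Every dead vertex is saturated or, by (A2) and Part 1, owns capacity at least $1/2$. Therefore $|C|\le4|z^0|+2Y\le202|z|$.
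\end{proof}

\subsection{The Complete MPC Algorithm for Matching and Vertex Cover}\label{sec:complete}
For the factor $1+\eps$ we use the following reduction of Mitrovi\'c and Sheu, which improves on earlier ones~\cite{McG05,FMU22}.

\begin{theorem}[{\cite[Theorem 1.1]{MS25}}, for MPC and constant $\eps$]\label{thm:boost}
Suppose that a constant-factor approximate maximum matching of a given graph can be computed in $T$ rounds. Then a $(1+\eps)$-approximate maximum matching can be computed in $O((T+1)\,\eps^{-7}\log(1/\eps))$ rounds, using $\poly(1/\eps)$ additional words per vertex.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\gamma=\delta/2$. We make a constant number of sequential calls to Lemma~\ref{lem:mpc}. Each takes $O((L/s)\log L)=O(L^{4/9}\log^{19/9}L)$ rounds.

\paragraph{Rounding} Let $C$ and $z$ be as in Lemma~\ref{lem:approx}. Sample each edge $e$ with probability $z_e/4$, and let $M$ consist of the sampled edges that meet no other sampled edge. Then $\E|M|\ge|z|/8$, and always $|M|\le|C|\le202|z|$. So $|M|\ge|z|/16$ with constant probability. We perform $O(\log n)$ independent runs in parallel, and abort any run that exceeds its memory or round bound. W.h.p.\ some run yields a vertex cover $C$ and a matching $M$ with $|C|\le3232|M|$, and we select such a run.

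\paragraph{Total memory} We use the filtering method of~\cite{LMSV11}. Suppose that $m'>0$ edges are not yet covered. Sample each of them with probability $\min\{1,n^{1+\gamma}/m'\}$, apply the above algorithm to the sample, and add the resulting vertices to the cover. This needs $O(m)+n^{1+\gamma+o(1)}=O(m+n^{1+\delta})$ memory.

A fixed vertex set that spans more than $2m'/n^\gamma$ uncovered edges spans no sampled edge with probability at most $e^{-2n}$. By a union bound over all $2^n$ sets, w.h.p.\ at most $2m'/n^\gamma$ edges remain uncovered. So $O(1/\gamma)$ iterations cover $G$. Taking the union of the covers and the largest of the matchings, we obtain a vertex cover $C$ and a matching $M$ of $G$ with $|C|\le A|M|$, for a constant $A=O(1/\delta)$.

\paragraph{The approximation factors} Let $\mu$ be the size of a maximum matching. Since $\mu\le|C|$, the matching $M$ is an $A$-approximation. Theorem~\ref{thm:boost} now gives a $(1+\eps)$-approximate matching.

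For the vertex cover, repeatedly compute such a matching and delete its vertices. Deleting the vertices of a matching $M$ reduces the maximum matching size by at least $|M|$. So after $\lceil A\ln(A/\eps)\rceil$ repetitions, the remaining graph has maximum matching size at most $\eps\mu/A$. One more call covers that graph with at most $\eps\mu$ vertices. The deleted vertices are the endpoints of a single matching of $G$, so there are at most $2\mu$ of them. Together they form a vertex cover of size at most $(2+\eps)\mu$, and every vertex cover has size at least $\mu$.
\end{proof}

\end{document}
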